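\documentclass[12pt,reqno]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal{U}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[The Batchelor scale in time-periodic flows]{The Batchelor scale bound for passive scalars in almost every time-periodic flow}
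\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time decay of a passive scalar in a time-periodic incompressible flow on $\T^d$, $d\geq2$. For almost every $C^r$ velocity field, $3\leq r<\infty$, in the sense of prevalence, we prove that the slowest exponential decay rate remains bounded as the diffusivity $\kappa$ tends to zero. The bound is a constant multiple of the stretching rate of the flow. Consequently, the time-averaged length scale of generic solutions is at least of order $\kappa^{1/2}$, as the Batchelor scale conjecture predicts. Exceptional flows have infinite codimension: any finite-parameter family avoids them after an arbitrarily small perturbation. We assume neither hyperbolicity nor mixing. The proof evaluates the trace of the solution operator in terms of periodic orbits, at prime times of order $\log(1/\kappa)$.
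\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A stirred scalar develops finer and finer filaments until diffusion erases them as fast as they are made. Batchelor~\cite{Batchelor} predicted that, in a smooth flow, this happens at a length scale of order $\kappa^{1/2}$, where $\kappa$ is the diffusivity.

We study this prediction for time-periodic stirring, the classical setting of chaotic advection. The equation is
\begin{equation}\label{eq:ad}
 \p_t f+u\cdot\nabla f=\kappa\Delta f \quad\text{on }\T^d=\R^d/\Z^d,\quad d\geq2,
\end{equation}
where $u(t,x)$ is divergence-free and $1$-periodic in $t$. Let $S_\kappa$ be the solution operator from time $0$ to time $1$. It is compact and preserves the space $L^2_0$ of mean-zero functions. We define the \emph{decay rate} $\gamma(\kappa)\in(0,+\infty]$ by
\begin{equation}
 e^{-\gamma(\kappa)}:=\text{spectral radius of }S_\kappa\text{ on }L^2_0 .
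\end{equation}
The leading eigenfunctions of $S_\kappa$ are the ``strange eigenmodes'', the recurring patterns seen in simulations and experiments~\cite{Pierrehumbert,RHG}. The energy identity ties decay to the length scale of the solution:
\begin{equation}\label{eq:energy}
 \frac{d}{dt}\log\norm{f}_{L^2}=-\frac{\kappa}{\ell(t)^2},\qquad
 \ell(t):=\frac{\norm{f(t)}_{L^2}}{\norm{\nabla f(t)}_{L^2}} .
\end{equation}
For shear flows with non-degenerate critical points, Albritton and Beekie~\cite{AB} constructed the slowest eigenmodes and deduced that $\ell(t)\approx\kappa^{1/4}$ at large times, for generic data with zero mean on streamlines. For general flows, the \emph{Batchelor scale conjecture} (see~\cite{MD,HPRY,Rowan}) asserts that typically $\ell\gtrsim\kappa^{1/2}$. In view of~\eqref{eq:energy}, it comes down to the following question.
\begin{quote}
 \textbf{(Q) Does $\gamma(\kappa)$ stay bounded as $\kappa\to0^+$?}
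\end{quote}

A standard example shows the difficulty. Replace one period of advection by composition with Arnold's cat map, followed by one unit of diffusion. Every non-zero Fourier mode is then sent to infinity, all mean-zero data decay double exponentially, and $\gamma(\kappa)=+\infty$ for every $\kappa$, see~\cite{FI}. Thus an upper bound on stretching does not by itself limit the decay rate. The operator $S_\kappa$ is far from normal, and it is not evident that it has any eigenvalue on $L^2_0$. In random flows, fresh noise keeps returning Fourier mass to low frequencies. A periodic flow applies the same operator forever, so that mechanism is absent.

We obtain two results.
\begin{enumerate}[leftmargin=*,label=(\Roman*)]
 \item The answer to \textbf{(Q)} is yes for almost every time-periodic flow, in every dimension. More strongly, it is yes outside a set of infinite codimension.
 \item For these flows and every small $\kappa$, strange eigenmodes exist, and the length scale of generic solutions is at least of order $\kappa^{1/2}$ in time average.
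\end{enumerate}

\subsection{Uniform bound on the decay rate}

For an integer $r\geq3$, let $X^r$ be the Banach space of $C^r$ maps $u:\T\times\T^d\to\R^d$ with $\operatorname{div}_x u=0$. Let $\varphi_t$ be the flow of $u$ from time $0$ to time $t$. Its \emph{stretching rate} is
\begin{equation}
 \lambda(u):=\lim_{n\to\infty}\frac1n\log\max\big(\norm{D\varphi_n}_{L^\infty},\norm{D\varphi_{-n}}_{L^\infty}\big)\leq\norm{\nabla u}_{L^\infty}.
\end{equation}
The limit exists by subadditivity. Matrices always carry the operator norm.

We understand ``almost every'' in the sense of Hunt, Sauer and Yorke~\cite{HSY}. A Borel set $\mathcal S\subset X^r$ is \emph{prevalent} if there is a random field $w$, with compactly supported law in $X^r$, such that for \emph{every} $u^0\in X^r$ we have $u^0+w\in\mathcal S$ almost surely. Prevalent sets are dense, and in finite dimensions they are the sets of full Lebesgue measure.

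\begin{theorem}\label{thm:main}
Let $d\geq2$ and $3\leq r<\infty$. There is a constant $C_*$, depending only on $d$ and $r$, such that the set of $u\in X^r$ satisfying
\begin{equation}\label{eq:main}
 \limsup_{\kappa\to0^+}\gamma(\kappa)\leq C_*\lambda(u)
\end{equation}
is prevalent.
\end{theorem}

The random field is explicit. Let $(e_j)_{j\geq1}$ be an orthogonal basis of the divergence-free fields in $L^2(\T\times\T^d)$, each element of which is a unit vector times the sine or cosine of $2\pi(\omega_0t+\omega\cdot x)$ with $(\omega_0,\omega)\in\Z^{1+d}$. Order the basis by increasing $|(\omega_0,\omega)|$ and set
\begin{equation}\label{eq:w}
 w:=\sum_{j\geq1}j^{-r-2}\xi_je_j,\qquad \xi_j\text{ independent and uniform on }[-1,1].
\end{equation}
The series converges absolutely in $X^r$. The coefficients are drawn once, so each realization is an ordinary time-periodic field, independent of $\kappa$. Theorem~\ref{thm:main} follows from the case $k=0$ of the next statement.

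\begin{theorem}[Infinite codimension]\label{thm:family}
Let $d\geq2$, $3\leq r<\infty$ and $k\geq0$. There is a constant $C_*$, depending only on $d$, $r$ and $k$, with the following property. Let $a\mapsto u^a$ be any locally Lipschitz map from $\R^k$ to $X^3$. Then, almost surely, \eqref{eq:main} holds simultaneously for all the fields
\[
 u=u^a+\varepsilon w,\qquad a\in\R^k,\quad\varepsilon\in\R\setminus\{0\}.
\]
\end{theorem}

\begin{remark}
Taking $u^a=au^0$, we find that the flow $u^0+w$ almost surely obeys the bound at every stirring amplitude at once, including all amplitudes at which periodic orbits bifurcate. Neither theorem excludes any small value of $\kappa$.
\end{remark}

Along the way we obtain a criterion which can be checked for an individual flow.

\begin{proposition}\label{prop:criterion}
Let $u\in X^3$. Suppose that $\varphi_p(z)=z$ for some $z\in\T^d$ and integer $p\geq1$, and that $D\varphi_p(z)$ either has the eigenvalue $1$ or has all its eigenvalues on the unit circle. Then~\eqref{eq:main} holds with $C_*$ depending only on $d$.
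\end{proposition}

When $d=2$, this covers every flow with a non-hyperbolic periodic orbit. In that dimension, the substance of the theorems is the case in which all periodic orbits are hyperbolic, as they are for the cat map.

\subsection{Limiting length scale}

We now translate~\eqref{eq:main} into statements about real-valued solutions.

\begin{corollary}\label{cor:scale}
Let $u\in X^3$ satisfy~\eqref{eq:main}, and let $\Gamma>C_*\lambda(u)$. There is $\kappa_0>0$ such that the following hold for all $\kappa\in(0,\kappa_0]$.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item There is a closed proper subspace $E_\kappa\subset L^2_0$ such that every solution with datum $f^{\rm in}\in L^2_0\setminus E_\kappa$ satisfies
\begin{equation}\label{eq:scale}
 -\lim_{t\to\infty}\frac1t\log\norm{f(t)}_{L^2}
 =\lim_{t\to\infty}\frac1t\int_0^t\frac{\kappa}{\ell(s)^2}\,ds=\gamma(\kappa)\leq\Gamma .
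\end{equation}
\item There is a solution whose datum is the real part of a leading eigenfunction of $S_\kappa$ on $L^2_0$ and which satisfies $\ell(t)\geq c\kappa^{1/2}$ for all $t\geq1$. Here $c>0$ depends only on $\Gamma$ and $\norm{\nabla u}_{L^\infty}$.
\end{enumerate}
\end{corollary}

\begin{remark}
By interpolation, $\norm{f}_{\dot H^{-1}}/\norm{f}_{L^2}\geq\ell$. The lower bounds therefore also apply to the filamentation length of Miles and Doering~\cite{MD}. Our results are one-sided. The reverse inequality $\gamma(\kappa)\gtrsim1$ is a mixing property, and it is not expected in the presence of elliptic islands.
\end{remark}

\subsection{Comparison with existing literature}

For Lipschitz flows with arbitrary time dependence, the general lower bound on $\norm{f(t)}_{L^2}$ is double exponential~\cite{Poon,MD}, and Rowan~\cite{Rowan} constructed solutions which decay superexponentially. The bounds of Seis~\cite{Seis} constrain the decay at times of order $\log(1/\kappa)$ and do not control $\gamma(\kappa)$.

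For random flows, Hairer, Punshon-Smith, Rosati and Yoo~\cite{HPRY} bounded the decay rate by a negative power of $\kappa$ when $u$ solves the stochastic Navier--Stokes equations. Bounds uniform in $\kappa$ were proved for white-in-time flows by Chemnitz and Chemnitz~\cite{CC} and Stacy~\cite{Stacy}. All these arguments use the renewal of the noise. The reverse inequality $\gamma\gtrsim1$ is known for stochastic Navier--Stokes flows~\cite{BBP} and for contact Anosov flows~\cite{TZ}.

For time-periodic flows, Liu and Haller~\cite{LH} obtained strange eigenmodes from an inertial manifold, under a gap condition on the Laplacian. An and Xu~\cite{AX} proved exponential lower bounds when the frequency is sufficiently large, depending on the data and on $\kappa$. Liss and Mattingly~\cite{LM} proved a version of Batchelor's law for the spectrum of a \emph{forced} scalar in one periodic flow, which is a different question. We know of no earlier bound on $\gamma(\kappa)$, uniform in $\kappa$, for a general class of time-periodic flows.

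Our method comes from the study of resonances. The expansion of weak-noise traces over periodic orbits is well known in physics~\cite{CDMV}. Jin and Zworski, with appendices by Naud~\cite{JZ}, used a trace formula to produce resonances of Anosov flows in a strip. Combined with the stochastic stability theorem of Dyatlov and Zworski~\cite{DZ}, this bounds $\gamma(\kappa)$ for steady Anosov flows. Closest in spirit to Theorem~\ref{thm:main} are the results of Adam~\cite{Adam} and J\'ez\'equel~\cite{Jezequel} on non-trivial resonances of typical analytic Anosov diffeomorphisms. These works depend on function spaces adapted to uniform hyperbolicity. They do not apply here, since $\varphi_1$ is isotopic to the identity of $\T^d$ and hence is never Anosov.

The use of a random perturbation such as~\eqref{eq:w} to control almost periodic orbits, and the distinction between recurrent and non-recurrent ones, follow Kaloshin and Hunt~\cite{KH}. Their estimates at period $n$ lose a factor $\exp(Cn^{1+\delta})$ because of recurrence, whereas we can only afford $\exp(Cn)$. We avoid that loss by using prime periods only.

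\subsection{Dimensional analysis}

From $[\lambda]=1/T$ and $[\kappa]=L^2/T$ we form the Batchelor length, together with the time needed to stretch it to the size of the box:
\[
 L_{\rm B}=(\kappa/\lambda)^{1/2},\qquad T_{\rm B}\approx\lambda^{-1}\log(1/\kappa).
\]
Up to a small fraction of $T_{\rm B}$, a point source remains a thin Gaussian, so $\tr S_\kappa^t$ can be computed. On the other hand, only about $L_{\rm B}^{-d}$ modes survive one period, and this number is merely exponential in $\lambda T_{\rm B}$. Suppose that, at such a time $t$, the trace differs by at least a power of $\kappa$ from $1$, the contribution of the constants. Then $e^{-\gamma t}$ is at least a power of $\kappa$, which means $\gamma\lesssim\lambda$. The main work is to show that the trace does differ from $1$.

\section{Decay rates via traces}\label{sec:trace}

\subsection{Conventions}\label{sec:conventions}

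Let $\varphi_{s,t}$ be the flow from time $s$ to time $t$. We call a pair $(\U,\Lambda)$ \emph{admissible} if $\Lambda>0$, $\U$ is an open ball in $X^3$, and for some $C$,
\begin{equation}\label{eq:adm}
 \norm{D\varphi_{s,t}}_{L^\infty}\leq Ce^{\Lambda|t-s|}\qquad\text{for all }s,t\in\R,\ u\in2\U .
\end{equation}
Here $2\U$ is the concentric ball of twice the radius. If $\lambda(u)<\Lambda$, then $\norm{D\varphi_{\pm n}}_{L^\infty}<e^{\Lambda n}$ for some $n$. This is an open condition, so $u$ lies in a ball $\U$ with $(\U,\Lambda)$ admissible. Since $X^3$ is separable, countably many such balls cover $\{\lambda<\Lambda\}$. Letting $\Lambda$ range over the positive rationals, we see that it suffices to fix an admissible pair and to prove, for the relevant $u\in\U$,
\begin{equation}\label{eq:goal}
 \limsup_{\kappa\to0^+}\gamma(\kappa)\leq C_*\Lambda .
\end{equation}

From now on $(\U,\Lambda)$ is fixed, $N$ is a sufficiently large integer, and
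\[
 W:=e^{6\Lambda N}.
\]
Multiplicative constants $c,C$ may depend on $(\U,\Lambda)$ and on the fixed data of Theorem~\ref{thm:family}, but not on $N$ or $\kappa$. \emph{Exponents, denoted $b,b_1,b_2,B$, depend only on $d,r,k$.} The value of $b$ may change from line to line. Constants and powers of $N$ are absorbed into powers of $W$ without comment.

The covariance of a diffusing particle is described by the matrix
\begin{equation}\label{eq:Sigma}
 \Sigma_t(x):=\int_0^tJ_{s,t}J_{s,t}^T\,ds,\qquad J_{s,t}:=D\varphi_{s,t}(\varphi_s(x)).
\end{equation}
It solves $\p_t\Sigma=I+A\Sigma+\Sigma A^T$ with $A=\nabla u(t,\varphi_t(x))$. Differentiate this equation and the equation for $\varphi_t$, and apply Duhamel's formula with~\eqref{eq:adm}. For $t\leq N$, this bounds $\Sigma_t$, $\nabla\Sigma_t$ and the first three derivatives of the flow by $CN^5e^{5\Lambda N}$. Hence, for $u\in2\U$ and $0\leq t\leq N$,
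\begin{equation}\label{eq:W}
\begin{gathered}
 |D^j_{(x,u)}\varphi_t(x)|\leq W\quad(j=1,2,3),\qquad|\nabla\Sigma_t|\leq W,\\
 c\min(t,1)I\leq\Sigma_t\leq W\min(t,1)I .
\end{gathered}
\end{equation}
Derivatives and distances in $u$ always refer to the norm of $X^3$.

In the rest of this section, $u\in2\U$ and $t\in[1,N]$ is an integer. Let $v_t(x)\in\R^d$ be a shortest representative of $\varphi_t(x)-x$ modulo $\Z^d$, and let $\sigma_t(x)$ be the smallest singular value of $D\varphi_t(x)-I$. The functions $|v_t|$ and $\sigma_t$ are Lipschitz in $x$, with constants $2W$ and $W$ respectively. We write $\Fix\varphi_t=\{v_t=0\}\subset\T^d$.

\subsection{Trace bounds}

Let $p_t(x,\cdot)$ be the solution of~\eqref{eq:ad} with datum $\delta_x$, and set
\[
 \Theta_\kappa(t):=\int_{\T^d}p_t(x,x)\,dx .
\]

\begin{lemma}\label{lem:reduction}
Let $B>0$. Suppose that, for all large $N$ and all $\kappa\leq W^{-B}$, there is an integer $t\in[N/4,N]$ with $|\Theta_\kappa(t)-1|\geq\kappa$. Then~\eqref{eq:goal} holds with $C_*=12(d+2)B$.
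\end{lemma}

\begin{proof}
Nash's argument~\cite{Nash} is unaffected by a divergence-free drift. For $\kappa\leq1$, it bounds the kernel of the solution operator over a time interval of length $1/2$ by $C\kappa^{-d/2}$. This kernel is non-negative and has integral one, so the square of its Hilbert--Schmidt norm is at most $C\kappa^{-d/2}$.

The operator $S_\kappa$ is a product of two such operators. It therefore has trace norm at most $C\kappa^{-d/2}$, and $\tr S_\kappa^t=\Theta_\kappa(t)$. Let $\mu_j$ be its non-zero eigenvalues on $L^2_0$, with algebraic multiplicity. Lidskii's theorem and Weyl's inequality~\cite{Simon} give
\[
 \Theta_\kappa(t)=1+\sum_j\mu_j^t,\qquad\sum_j|\mu_j|\leq C\kappa^{-d/2}.
\]
Now take $N=\lfloor\log(1/\kappa)/(6\Lambda B)\rfloor$ and $t$ as in the hypothesis. Then
\[
 \kappa\leq|\Theta_\kappa(t)-1|\leq C\kappa^{-d/2}e^{-\gamma(\kappa)(N/4-1)} .
\]
Taking logarithms and letting $\kappa\to0^+$ proves the lemma.
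\end{proof}

We compare $\Theta_\kappa(t)$ with the integral
\begin{equation}\label{eq:Q}
 Q_\kappa(t):=\int_{\T^d}\frac{1}{(4\pi\kappa)^{d/2}\sqrt{\det\Sigma_t(x)}}
 \exp\Big(-\frac{|\Sigma_t(x)^{-1/2}v_t(x)|^2}{4\kappa}\Big)\,dx .
\end{equation}

\begin{proposition}\label{prop:gauss}
If $\kappa\leq W^{-100d}$, then $|\Theta_\kappa(t)-Q_\kappa(t)|\leq\kappa^{1/3}(1+Q_\kappa(t))$.
\end{proposition}

The proof is in Appendix~\ref{app:gauss}. In particular, $Q_\kappa(t)\geq3$ implies $\Theta_\kappa(t)\geq2$.

\subsection{Contribution of periodic points}

Near an almost degenerate periodic point, the set of almost periodic points is unusually large.

\begin{lemma}\label{lem:tube}
Let $0<\delta\leq1$ and $0<s_0\leq(\delta/(4W))^{1/2}$. Suppose that $|v_t(x)|\leq\delta/4$ and $s_0\sigma_t(x)\leq\delta/4$. Then $|v_t|\leq\delta$ on a subset of $B(x,\delta^{1/2})$ of volume at least $cs_0(\delta/W)^{d-1}$.
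\end{lemma}

\begin{proof}
Choose a unit vector $e$ with $|(D\varphi_t(x)-I)e|=\sigma_t(x)$. By Taylor's formula, $|v_t(x+se)|\leq3\delta/4$ for $0\leq s\leq s_0$. The $\delta/(8W)$-neighborhood of this segment has the required properties.
\end{proof}

\begin{lemma}\label{lem:resonant}
If $\kappa\leq W^{-100d}$ and some $z\in\Fix\varphi_t$ has $\sigma_t(z)\leq W^{-2d}$, then $\Theta_\kappa(t)\geq2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:tube} with $\delta=\kappa^{1/2}$ and $s_0=\delta W^{2d}/4$. The resulting set has volume at least $c\kappa^{d/2}W^{d+1}$. On it, the integrand in~\eqref{eq:Q} is at least $c\kappa^{-d/2}W^{-d/2}$. Hence $Q_\kappa(t)\geq cW^{d/2+1}\geq3$.
\end{proof}

For the non-degenerate case, let $K\geq W$. We say that $\varphi_t$ is \emph{$K$-regular} if
\begin{equation}
 |v_t(x)|+\sigma_t(x)\geq K^{-1}\qquad\text{for all }x\in\T^d .
\end{equation}
In that case $|v_t(z+y)|\geq|y|/K-K|y|^2/2>0$ for $z\in\Fix\varphi_t$ and $0<|y|\leq K^{-2}$. So the fixed points are $K^{-2}$-separated, and there are at most $CK^{2d}$ of them. We define
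\begin{equation}\label{eq:Z}
 Z_t=Z_t(u):=\sum_{z\in\Fix\varphi_t}\frac1{|\det(I-D\varphi_t(z))|}.
\end{equation}

\begin{lemma}\label{lem:laplace}
Let $K\geq W$ and $\kappa\leq K^{-100d}$.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item If $z\in\Fix\varphi_t$ and $\sigma_t(z)\geq K^{-1}$, then the ball $B(z,\kappa^{2/5})$ contributes
\[
 (1+O(\kappa^{1/6}))\,|\det(I-D\varphi_t(z))|^{-1}
\]
to the integral~\eqref{eq:Q}.
\item If $\varphi_t$ is $K$-regular, then $|\Theta_\kappa(t)-Z_t|\leq C\kappa^{1/6}(1+Z_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $G=D\varphi_t(z)$ and $\varrho=\kappa^{2/5}$. For $|y|\leq\varrho$, \eqref{eq:W} gives
\[
 v_t(z+y)=(G-I)y+O(W\varrho^2),\qquad\Sigma_t(z+y)=\Sigma_t(z)+O(W\varrho).
\]
Recall that $\Sigma_t\geq cI$. Dropping the two error terms therefore changes the logarithm of the integrand by $O(W^3\varrho^3/\kappa)=O(\kappa^{1/6})$. The resulting Gaussian has integral $|\det(I-G)|^{-1}$ over $\R^d$. The fraction of its mass outside the ball is $O(\kappa)$, because there
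\[
 |\Sigma_t(z)^{-1/2}(G-I)y|^2/\kappa\geq K^{-3}\varrho^2/\kappa\geq\kappa^{-1/6}.
\]

(b) The balls in (a) are disjoint. Suppose that $|v_t(x)|\leq K^{-4}$. Then $\sigma_t(x)\geq1/(2K)$, and $y\mapsto y-(D\varphi_t(x)-I)^{-1}v_t(y)$ is a contraction of the closed ball of radius $4K|v_t(x)|$ about $x$. That ball thus contains a fixed point of $\varphi_t$. It follows that $|v_t|\geq\varrho/(4K)$ outside the balls in (a), where the integrand is then at most $C\kappa^{-d/2}\exp(-c\kappa^{-1/6})$. We conclude by (a) and Proposition~\ref{prop:gauss}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
We verify the hypothesis of Lemma~\ref{lem:reduction} with $B=200d^2$. If $1$ is an eigenvalue of $D\varphi_p(z)$, then Lemma~\ref{lem:resonant} applies to any multiple $t\in[N/4,N]$ of $p$.

Suppose instead that all eigenvalues lie on the unit circle. The return times of a torus rotation to a neighborhood of the identity have bounded gaps. So for large $N$ there is a multiple $t\in[N/4,N]$ of $p$ with $|\det(I-D\varphi_t(z))|\leq1/4$. If $\sigma_t(z)\leq W^{-2d}$, use Lemma~\ref{lem:resonant}. Otherwise Lemma~\ref{lem:laplace}(a), with $K=W^{2d}$, gives $Q_\kappa(t)\geq3$. In both cases $\Theta_\kappa(t)\geq2$.
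\end{proof}

\section{Prime periods and the limiting length scale}\label{sec:prime}

\subsection{Overview of the proof}

By Lemma~\ref{lem:reduction}, fast decay forces $\Theta_\kappa(t)\approx1$ for \emph{every} integer $t\in[N/4,N]$. By Lemma~\ref{lem:laplace}, this can happen at a given $t$ in only two ways. Either $\varphi_t$ has an almost degenerate, almost fixed point, or $Z_t$ is very close to $1$. The second possibility is realized by the cat map, for which $Z_t=1$ for all $t$.

We show that each of these coincidences is unlikely, and that coincidences at different times impose independent conditions on $u$. For this we must perturb an orbit at one of its points without touching the other points, or the other orbits under consideration. Such a perturbation costs only a power of $W$ if the points are separated by a power of $W^{-1}$. In general they need not be, since a long orbit may shadow a shorter one several times. An orbit of \emph{prime} period, however, can do so only by staying near a fixed point of $\varphi_1$, and these are easy to treat directly.

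\subsection{Orbits of prime period}

Let $\mathcal P_N$ be the set of primes in $[N/4,N/2]$. Its cardinality tends to infinity with $N$. Set
\[
 \rho:=W^{-2d-6}.
\]
Proposition~\ref{prop:criterion} and Lemma~\ref{lem:resonant} will allow us to assume the following.
\begin{enumerate}[leftmargin=*,label=(H\arabic*)]
\item\label{H1} For each $z\in\Fix\varphi_1$, the matrix $D\varphi_1(z)$ does not have the eigenvalue $1$, and it has an eigenvalue of modulus greater than $1$.
\item\label{H2} $\sigma_t(z)>W^{-2d}$ for all integers $t\in[N/4,N]$ and all $z\in\Fix\varphi_t$.
\end{enumerate}
Under \ref{H1}, the set $\Fix\varphi_1$ is finite, and possibly empty.

\begin{lemma}\label{lem:prime}
Let $u\in\U$ satisfy \ref{H1}, let $N$ be large depending on $u$, and assume \ref{H2}. Let $n\in\mathcal P_N$, and let $1\leq j\leq N/2$ be an integer not divisible by $n$. If $|v_n(x)|\leq W^2\rho$ and $|v_j(x)|\leq W^2\rho$, then $\sigma_n(x)\geq W^{-2d}/2$. If moreover $x\in\Fix\varphi_n$, then $x\in\Fix\varphi_1$.
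\end{lemma}

\begin{proof}
Write $x_i=\varphi_i(x)$. By~\eqref{eq:W}, both $\dist(x_{i+j},x_i)$ and $\dist(x_{i+n},x_i)$ are at most $W^3\rho$ for $0\leq i\leq N$. Since $j\leq2n$, we obtain
\[
 \dist(x_{(i+j)\bmod n},x_i)\leq3W^3\rho,\qquad0\leq i<n .
\]
As $n$ is prime, $j$ generates $\Z/n\Z$. So fewer than $n$ such steps lead from $x_0$ to $x_1$, and $|v_1(x)|\leq3NW^3\rho$.

By \ref{H1} and compactness, a point at which $|v_1|$ is small lies within $C_u|v_1|$ of $\Fix\varphi_1$. Hence there is $z\in\Fix\varphi_1$ with $|x-z|\leq W^4\rho=W^{-2d-2}$. By \ref{H2},
\[
 \sigma_n(x)\geq W^{-2d}-W|x-z|,\qquad|v_n(x)|\geq W^{-2d}|x-z|-W|x-z|^2 .
\]
These two inequalities give the two assertions.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $u$ satisfy \ref{H1}, and let $N$ be large depending on $u$. Then all but at most $d\cdot\#\Fix\varphi_1$ of the primes $n\in\mathcal P_N$ satisfy
\begin{equation}\label{eq:fixed}
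 \sum_{z\in\Fix\varphi_1}|\det(I-D\varphi_n(z))|^{-1}\leq\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\Fix\varphi_1$, and let $\mu\neq1$ be an eigenvalue of $D\varphi_1(z)$ of modulus one. At most one $n\in\mathcal P_N$ satisfies $|\mu^n-1|\leq N^{-2}$. Indeed, given two such primes $n,n'$, we could write $1=\alpha n+\alpha'n'$ with integers $|\alpha|,|\alpha'|\leq N$ and deduce $|\mu-1|\leq2/N$. This is false for large $N$.

Discard these primes, for all $z$ and $\mu$. For the remaining ones, $|\det(I-D\varphi_1(z)^n)|\geq c_uN^{-2d}\mu_z^n$, where $\mu_z>1$ is the spectral radius of $D\varphi_1(z)$. The right-hand side tends to infinity with $N$.
\end{proof}

\subsection{Perturbations of the period map}

For $h\in X^3$, define
\[
 \widetilde h(x):=\int_0^1D\varphi_t(x)^{-1}h(t,\varphi_t(x))\,dt .
\]
The derivative of $\varphi_1$ with respect to $u$ in the direction $h$ is $(D\varphi_1)\widetilde h$. By the chain rule, the derivative of $\varphi_n$ is $\mathcal D_n\widetilde h$, where
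\begin{equation}\label{eq:Dn}
 \mathcal D_nV(x):=\sum_{l=0}^{n-1}D\varphi_{n-l}(\varphi_l(x))\,V(\varphi_l(x)).
\end{equation}
For $n\leq N$ we have $\norm{\mathcal D_nV}_{C^1}\leq W^3\norm V_{C^1}$. Note that $\mathcal D_nV$ is also the derivative at $s=0$ of the $n$th iterate of $\varphi_1\circ\exp(sV)$, where $\exp(sV)$ is the flow of $V$.

We will use the following localized fields. Let $V^0$ be a constant field ($q=0$) or a traceless linear field ($q=1$) on $\R^d$, of norm one. Then $V^0=\operatorname{div}\Psi$ for the skew matrix
\[
 \Psi_{il}(y)=(V^0_iy_l-V^0_ly_i)/(d+q-1).
\]
Cutting off $\Psi$ at a small scale $\varrho$ and translating, we obtain a smooth divergence-free field $V$ with
\begin{equation}\label{eq:bump}
 \operatorname{supp}V\subset B(z,\varrho),\qquad V(z+y)=V^0(y)\text{ for small }y,\qquad\norm V_{C^j}\leq C_j\varrho^{-j}.
\end{equation}

Probability enters only through the next estimate, which is proved in Appendix~\ref{app:small}. Here and in Section~\ref{sec:unlikely}, $u^0\in X^3$ is arbitrary, $\varepsilon$ lies in a fixed compact subset of $\R\setminus\{0\}$, and $\PP$ refers to the random field $u=u^0+\varepsilon w$. All bounds are uniform in $u^0$ and $\varepsilon$.

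\begin{proposition}[Small-ball estimate]\label{prop:small}
Let $R$ be large and let $\mathcal B\subset X^3$ be closed, with $R^{-1}$-neighborhood contained in $2\U$. Let $F$ be a $C^2$ map from this neighborhood to $\R^p$ whose first and second derivatives are bounded by $R$. Suppose that, for each $u\in\mathcal B$:
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item $DF(u)h=T_u\widetilde h$ for a linear map $T_u$ with $|T_uV|\leq R\norm V_{C^1}$;
\item there are divergence-free fields $V_1,\dots,V_p$ on $\T^d$ with $\norm{V_i}_{C^{d+6}}\leq R$ and $|\det(T_uV_1,\dots,T_uV_p)|\geq R^{-1}$.
\end{enumerate}
Then, with $b$ depending only on $d,r,p$,
\[
 \PP\big(u\in\mathcal B,\ |F(u)-y|\leq\delta\big)\leq R^b\delta^p\qquad\text{for all }y\in\R^p,\ \delta>0 .
\]
\end{proposition}

\subsection{Two unlikely configurations}\label{sec:unlikely}

Set $m:=4k+6$, and let $\nn=(n_1,\dots,n_m)$ be distinct primes in $\mathcal P_N$. We call $\xx=(x_1,\dots,x_m)\in(\T^d)^m$ \emph{$\varrho$-separated} if
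\[
 \dist(x_i,\varphi_l(x_j))\geq\varrho\qquad\text{for all }i,j\text{ and }0\leq l<n_j\text{ with }(j,l)\neq(i,0).
\]
Let $\mathcal A_N(\nn)$ be the set of $u\in\U$ for which some $\rho$-separated $\xx$ satisfies
\begin{equation}\label{eq:A}
 |v_{n_i}(x_i)|+\sigma_{n_i}(x_i)\leq K^{-1},\qquad i=1,\dots,m .
\end{equation}

\begin{proposition}[Almost degenerate orbits]\label{prop:A}
There is $b_1$ such that, for all $K\geq W^{4d+15}$,
\[
 \PP\big(\dist(u,\mathcal A_N(\nn))\leq K^{-2}\big)\leq W^{b_1}K^{-m/2}.
\]
\end{proposition}

\begin{proof}
Let $\delta=8/K$. If $\dist(u,\U)\leq K^{-2}$, let $\Omega(u)$ be the set of $\rho/2$-separated $\xx$ with $|v_{n_i}(x_i)|\leq\delta$ for all $i$. Otherwise let $\Omega(u)$ be empty. We estimate the volume $|\Omega(u)|$ in two ways.

First fix $\xx$, together with a lift to $(\R^d)^m$. Let $\mathcal B$ be the set of $u$ with $\dist(u,\U)\leq K^{-2}$ for which $\xx$ is $\rho/2$-separated, and let
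\[
 F(u)=(\varphi_{n_i}(x_i))_{i\leq m}\in\R^{dm}.
\]
For each $i$ and each coordinate vector $e$, let $V$ be the field~\eqref{eq:bump} with $z=x_i$, $\varrho=\rho/4$ and $V^0=e$. By separation and~\eqref{eq:Dn},
\[
 \mathcal D_{n_i}V(x_i)=D\varphi_{n_i}(x_i)e,\qquad\mathcal D_{n_j}V(x_j)=0\quad(j\neq i).
\]
By incompressibility, the determinant in Proposition~\ref{prop:small}(ii) has modulus $1$. That proposition thus applies with $R=W^b$, independently of $K$. Since $|\varphi_{n_i}(x_i)-x_i|\leq CN$, the event $\xx\in\Omega(u)$ confines $F(u)$ to at most $(CN)^{dm}$ balls of radius $C\delta$. Its probability is therefore at most $W^b\delta^{dm}$. Integrating in $\xx$,
\begin{equation}\label{eq:expect}
 \mathbb E|\Omega(u)|\leq W^b\delta^{dm}.
\end{equation}

Next suppose that $\dist(u,\mathcal A_N(\nn))\leq K^{-2}$. By~\eqref{eq:W}, there is a $3\rho/4$-separated $\xx$ with $|v_{n_i}(x_i)|+\sigma_{n_i}(x_i)\leq\delta/4$ for all $i$. Apply Lemma~\ref{lem:tube} at each $x_i$, with $s_0=(\delta/(4W))^{1/2}$. Because $2W\delta^{1/2}\leq\rho/4$, the product of the resulting sets lies in $\Omega(u)$. Hence
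\[
 |\Omega(u)|\geq\big(cW^{-d}\delta^{d-1/2}\big)^m .
\]
Markov's inequality and~\eqref{eq:expect} complete the proof.
\end{proof}

We turn to the second coincidence. For $K\geq W$ and $\eta>0$, let $\mathcal T_N(\nn)$ be the set of $u\in\U$ such that, for each $i$, the map $\varphi_{n_i}$ is $K$-regular, $|Z_{n_i}-1|\leq\eta$, and some $z_i\in\Fix\varphi_{n_i}$ satisfies
\begin{equation}\label{eq:T}
 |v_1(z_i)|\geq K^{-1},\qquad\min_{j\neq i}|v_{n_j}(z_i)|\geq K^{-1},\qquad|D\varphi_{n_i}(z_i)^2-I|\geq K^{-1}.
\end{equation}
The last condition ensures that the weight of $z_i$ in~\eqref{eq:Z} can be changed to first order, as the next lemma shows.

\begin{lemma}\label{lem:matrix}
Let $G\in SL_d(\R)$, with $|G|\leq W$ and $I-G$ invertible. There is a traceless matrix $M$ with $|M|=1$ and
\[
 \tr\big((I-G)^{-1}GM\big)\geq\frac{|G^2-I|}{32W^3}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the traceless part of $(I-G)^{-1}G=(I-G)^{-1}-I$. The choice $M=H^T/|H|$ makes the trace at least $|H|$; if $H=0$, any $M$ does so. It remains to bound $|H|$ from below.

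For every orthogonal $O$ we have $[G,O]=(I-G)[H,O](I-G)$, so $|G-OGO^{-1}|\leq8W^2|H|$. Averaging over the orthogonal group gives $|G-\beta I|\leq8W^2|H|$, where $\beta=\tr G/d$. Every eigenvalue of $G$ lies within this distance of $\beta$, and their product is $1$. Hence $||\beta|-1|\leq8W^2|H|$. Thus one of $|G\pm I|$ is at most $16W^2|H|$, and $|G^2-I|\leq32W^3|H|$.
\end{proof}

\begin{proposition}[Periodic orbit sums close to one]\label{prop:T}
There is $b_2$ such that, for all $K\geq W$ and $0<\eta\leq K^{-b_2}$,
\[
 \PP\big(\dist(u,\mathcal T_N(\nn))\leq\eta^2\big)\leq K^{b_2}\eta^m .
\]
\end{proposition}

\begin{proof}
Let $\mathcal B=\{u:\dist(u,\mathcal T_N(\nn))\leq\eta^2\}$ and $F=(Z_{n_1},\dots,Z_{n_m})$. We check the hypotheses of Proposition~\ref{prop:small} with $R=K^b$.

\emph{Step 1: Regularity.} On the $K^{-3}$-neighborhood of $\mathcal T_N(\nn)$, each $\varphi_{n_i}$ is $2K$-regular by~\eqref{eq:W}. Write $n=n_i$. By the implicit function theorem and compactness, the fixed points of $\varphi_n$ are locally constant in number and are $C^2$ functions of $u$. Let $z$ be one of them and $G=D\varphi_n(z)$. A first-order variation $\psi$ of $\varphi_n$ produces the variations
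\[
 \dot z=(I-G)^{-1}\psi(z),\qquad\dot G=D\psi(z)+D^2\varphi_n(z)\dot z,
\]
\[
 \dot Z_n=\sum_{z\in\Fix\varphi_n}\frac{\tr((I-G)^{-1}\dot G)}{|\det(I-G)|}.
\]
There are at most $CK^{2d}$ terms, and $|(I-G)^{-1}|\leq2K$. Taking $\psi=\mathcal D_n\widetilde h$ gives (i). Differentiating once more and using~\eqref{eq:W}, we see that the first two derivatives in $u$ of $z$, $G$ and $F$ are bounded by $K^b$.

Consequently, if $b_2$ is large, every $u\in\mathcal B$ satisfies $|Z_{n_i}-1|\leq2\eta$ for all $i$. It also has points $z_i\in\Fix\varphi_{n_i}$ obeying~\eqref{eq:T} with $2K$ in place of $K$.

\emph{Step 2: Independence.} Fix $u\in\mathcal B$, and let $\mathcal F=\bigcup_j\Fix\varphi_{n_j}$. This set is invariant under $\varphi_1$. By~\eqref{eq:T}, the point $z_i$ has minimal period $n_i$. By~\eqref{eq:T} and the separation of the fixed points of $\varphi_{n_i}$, it is the only point of $\mathcal F$ in $B(z_i,K^{-3})$.

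Let $G_i=D\varphi_{n_i}(z_i)$, and let $M_i$ be the matrix given by Lemma~\ref{lem:matrix}. Let $V_i$ be the field~\eqref{eq:bump} with $z=z_i$, $\varrho=K^{-3}$ and $V^0(y)=M_iy$. We compute $T_uV_i$ by differentiating along the maps $\varphi_1\circ\exp(sV_i)$. These maps agree with $\varphi_1$ on $\mathcal F$, and their derivatives agree with $D\varphi_1$ on $\mathcal F\setminus\{z_i\}$. For small $s$, the sums $Z_{n_j}$ with $j\neq i$ are therefore unchanged. In $Z_{n_i}$, only the $n_i$ points of the orbit of $z_i$ are affected, and each acquires the weight $|\det(I-G_ie^{sM_i})|^{-1}$.

Thus $(T_uV_1,\dots,T_uV_m)$ is a diagonal matrix, with entries
\[
 \frac{n_i\tr((I-G_i)^{-1}G_iM_i)}{|\det(I-G_i)|}\geq\frac1{(2W)^d\cdot64KW^3}\geq K^{-b}.
\]
This proves (ii). Proposition~\ref{prop:small}, with $y=(1,\dots,1)$ and $\delta=2\sqrt m\,\eta$, gives the result after increasing $b_2$ if necessary.
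\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:family}}

By Section~\ref{sec:conventions} and a countable union, it suffices to fix an admissible pair and a compact set $\Pi\subset\R^k\times(\R\setminus\{0\})$. We must show that, almost surely, \eqref{eq:goal} holds for every $u=u^a+\varepsilon w$ which lies in $\U$ and has $(a,\varepsilon)\in\Pi$. Choose
\[
 K:=W^{\max(4d+15,\,b_1+3)},\qquad\eta:=K^{-b_2-3}.
\]
Then choose $B$ so that $W^B\geq\max(K^{100d},\eta^{-7})$. It depends only on $d,r,k$.

\emph{Step 1: The family avoids both configurations.} The map $(a,\varepsilon)\mapsto u^a+\varepsilon w$ is Lipschitz on $\Pi$, with a deterministic constant. For each $\delta\in(0,1)$, there is thus a deterministic set of at most $C\delta^{-k-1}$ parameters in $\Pi$ whose fields are $\delta$-dense in the family. We use this with $\delta=K^{-2}$ in Proposition~\ref{prop:A}, and with $\delta=\eta^2$ in Proposition~\ref{prop:T}.

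There are at most $N^m\leq W$ tuples $\nn$. Since $m=4k+6$, the probability that the family meets some $\mathcal A_N(\nn)$ or $\mathcal T_N(\nn)$ is at most
\[
 CW\big(K^{2k+2}W^{b_1}K^{-m/2}+\eta^{-2k-2}K^{b_2}\eta^m\big)\leq CW^{-2}.
\]
This is summable in $N$. By the Borel--Cantelli lemma, almost surely the whole family avoids all these sets for all large $N$. We fix such a realization. The rest of the proof is deterministic.

\emph{Step 2: Reductions.} Let $u\in\U$ be a member of the family. If \ref{H1} fails, then, since $\det D\varphi_1=1$, Proposition~\ref{prop:criterion} applies with $p=1$ and we are done. So assume \ref{H1}. Let $N$ be large depending on $u$, and let $\kappa\leq W^{-B}$. By Lemma~\ref{lem:reduction}, it suffices to find an integer $t\in[N/4,N]$ with $|\Theta_\kappa(t)-1|\geq\kappa$. If \ref{H2} fails, Lemma~\ref{lem:resonant} provides one. So assume \ref{H2} as well.

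\emph{Step 3: $\varphi_n$ is $K$-regular for all but at most $m-1$ primes $n\in\mathcal P_N$.} Otherwise there are $\nn$ and $\xx$ satisfying~\eqref{eq:A}. Since $u\notin\mathcal A_N(\nn)$, we have $\dist(x_i,\varphi_l(x_j))<\rho$ for some $0\leq l<n_j$ with $(j,l)\neq(i,0)$.

If $j=i$, then $|v_l(x_i)|<\rho$ and $0<l<n_i$. If $j\neq i$, then $|v_{n_j}(\varphi_l(x_j))|\leq W/K\leq W\rho$, and hence $|v_{n_j}(x_i)|\leq3W\rho$. In either case, Lemma~\ref{lem:prime} gives $\sigma_{n_i}(x_i)\geq W^{-2d}/2$. This contradicts~\eqref{eq:A}.

\emph{Step 4: Conclusion.} By Step 3 and Lemma~\ref{lem:fixed}, we can choose distinct $n_1,\dots,n_m\in\mathcal P_N$ such that each $\varphi_{n_i}$ is $K$-regular and each $n_i$ satisfies~\eqref{eq:fixed}.

Suppose that $|Z_{n_i}-1|\leq\eta$ for all $i$. By~\eqref{eq:fixed}, there are then points $z_i\in\Fix\varphi_{n_i}\setminus\Fix\varphi_1$. By the last assertion of Lemma~\ref{lem:prime}, $|v_1(z_i)|$ and $|v_{n_j}(z_i)|$, $j\neq i$, exceed $W^2\rho\geq K^{-1}$. By \ref{H2} at time $2n_i$,
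\[
 |D\varphi_{n_i}(z_i)^2-I|\geq\sigma_{2n_i}(z_i)\geq K^{-1}.
\]
Thus $u\in\mathcal T_N(\nn)$, contrary to Step 1.

Hence $|Z_n-1|>\eta\geq\kappa^{1/7}$ for some $n=n_i$. Lemma~\ref{lem:laplace}(b) now gives
\[
 |\Theta_\kappa(n)-1|\geq|Z_n-1|-C\kappa^{1/6}(2+|Z_n-1|)\geq\eta/2\geq\kappa .
\]
This proves Theorem~\ref{thm:family}.

For Theorem~\ref{thm:main}, take $k=0$ and $\varepsilon=1$. The law of $w$ has compact support in $X^r$, so only measurability remains. The compact operator $S_\kappa$ depends continuously in norm on $(\kappa,u)\in(0,\infty)\times X^r$, and hence so does its spectral radius on $L^2_0$. The function $\lambda$ is upper semicontinuous. Therefore~\eqref{eq:main} defines a Borel set. \qed

\subsection{Proof of Corollary~\ref{cor:scale}}

Choose $\kappa_0$ so that $\gamma:=\gamma(\kappa)\leq\Gamma$ for $\kappa\leq\kappa_0$. Let $P$ be the spectral projection of $S_\kappa$ onto its eigenvalues of modulus $e^{-\gamma}$. It is non-zero, has finite rank, and commutes with complex conjugation. Set $E_\kappa=L^2_0\cap\ker P$.

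If $Pf^{\rm in}\neq0$, the Jordan form on the range of $P$ shows that $\norm{PS_\kappa^nf^{\rm in}}_{L^2}^{1/n}\to e^{-\gamma}$. Together with the spectral radius formula, this gives $\norm{f(n)}_{L^2}^{1/n}\to e^{-\gamma}$. Since $\norm{f(t)}_{L^2}$ is non-increasing, (a) follows from~\eqref{eq:energy}.

For (b), let $S_\kappa\Phi=\mu\Phi$ with $|\mu|=e^{-\gamma}$, normalized so that $f^{\rm in}:=\operatorname{Re}\Phi\neq0$. Then $(S_\kappa-\mu)(S_\kappa-\bar\mu)f^{\rm in}=0$. By periodicity,
\[
 |\mu|^2f(t)=2(\operatorname{Re}\mu)f(t+1)-f(t+2),\qquad t\geq0 .
\]
Hence $\norm{f(t)}_{L^2}\leq3e^{2\gamma}\norm{f(t+1)}_{L^2}$. By~\eqref{eq:energy}, the integral of $\kappa\ell^{-2}$ over any unit time interval is at most $2\Gamma+\log3$.

As in~\cite{Poon,MD}, the $H^1$ energy identity and the inequality $\norm{\nabla f}_{L^2}^2\leq\norm f_{L^2}\norm{\Delta f}_{L^2}$ yield $(\ell^{-2})'\leq2\norm{\nabla u}_{L^\infty}\ell^{-2}$. Integrate this from $s$ to $t$ and average over $s\in[t-1,t]$. For $t\geq1$, we obtain
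\[
 \kappa\ell(t)^{-2}\leq(1+2\norm{\nabla u}_{L^\infty})(2\Gamma+\log3),
\]
which proves (b). \qed

\section{Future questions}

Theorem~\ref{thm:family} does not say that the exceptional set is empty.
\begin{enumerate}
\item[(I)] Is $\gamma(\kappa)$ bounded as $\kappa\to0^+$ for \emph{every} smooth time-periodic flow on $\T^d$?
\end{enumerate}
We have made no use of the topology of $\varphi_1$. The cat map suggests that a positive answer must exploit the isotopy to the identity.

The constant $C_*$ deteriorates as $r$ grows, because our perturbations are localized at exponentially small scales.
\begin{enumerate}
\item[(II)] Prove Theorem~\ref{thm:main} in $C^\infty$, or for almost every parameter in an explicit family such as the alternating sine flows.
\end{enumerate}

Finally, the bound in Corollary~\ref{cor:scale}(a) is a time average. The proof of part (b) suggests that a pointwise bound requires control of the number of leading eigenvalues.
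\begin{enumerate}
\item[(III)] For almost every flow, does $\liminf_{t\to\infty}\ell(t)\gtrsim\kappa^{1/2}$ hold for generic data?
\end{enumerate}

\appendix

\section{Gaussian approximation of the fundamental solution}\label{app:gauss}

We prove Proposition~\ref{prop:gauss}. Let $L=\log(1/\kappa)$, fix $x$, and work first on $\R^d$. For $0<s\leq t$, define
\[
 q_s(y):=\frac{e^{-|Y|^2}}{(4\pi\kappa)^{d/2}\sqrt{\det\Sigma_s(x)}},\qquad
 Y:=\frac{\Sigma_s(x)^{-1/2}(y-\varphi_s(x))}{2\sqrt\kappa}.
\]
By the equation for $\Sigma_s$, this Gaussian solves~\eqref{eq:ad} with datum $\delta_x$ and with $u$ replaced by the divergence-free affine field
\[
 u^{\rm lin}(s,y)=u(s,\varphi_s(x))+\nabla u(s,\varphi_s(x))(y-\varphi_s(x)).
\]
Thus $(\p_s+u\cdot\nabla-\kappa\Delta)q=g$, where $g:=(u-u^{\rm lin})\cdot\nabla q$. By Taylor's formula and~\eqref{eq:W},
\[
 |g|\leq C\kappa|\Sigma_s||Y|^2\cdot\kappa^{-1/2}|\Sigma_s^{-1/2}||Y|\,q\leq C\kappa^{1/2}W|Y|^3q .
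\]
We split this bound as $|g|\leq\theta q+\zeta$, where
\[
 \theta:=C\kappa^{1/2}WL^3,\qquad\zeta:=|Y|^3q\,\mathbf 1_{\{|Y|>L\}} .
\]
Since $N\leq W\leq\kappa^{-1/200}$, we have $\theta t\leq\kappa^{2/5}$.

Let $\bar q$ and $\bar\zeta$ be the periodizations in $y$. Then $\norm{\bar\zeta_s}_{L^1}\leq Ce^{-L^2/2}$ for all $s$. For $s\geq1/2$, the bounds $cI\leq\Sigma_s\leq\kappa^{-1}I$ also give $\norm{\bar\zeta_s}_{L^\infty}\leq C\kappa^{-d/2}e^{-L^2/2}$.

Let $S(t,s)$ be the solution operator of~\eqref{eq:ad} from time $s$ to time $t$. For $s\leq1/2$ we use Nash's bound $\norm{S(t,s)}_{L^1\to L^\infty}\leq C\kappa^{-d/2}$, and for $s\geq1/2$ the maximum principle. This gives
\[
 \int_0^t\norm{S(t,s)\bar\zeta_s}_{L^\infty}\,ds\leq CN\kappa^{-d/2}e^{-L^2/2}\leq\kappa .
\]
Moreover,
\[
 (\p_s+u\cdot\nabla-\kappa\Delta)(e^{-\theta s}\bar q)\leq\bar\zeta,\qquad
 (\p_s+u\cdot\nabla-\kappa\Delta)(e^{\theta s}\bar q)\geq-2\bar\zeta .
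\]
Apply Duhamel's formula on $[s_0,t]$, use the positivity of $S(t,s)$, and let $s_0\to0^+$. Since $\bar q_{s_0}\rightharpoonup\delta_x$, we obtain
\[
 e^{-\theta t}\bar q_t(y)-\kappa\leq p_t(x,y)\leq e^{\theta t}\bar q_t(y)+2\kappa .
\]
Now set $y=x$. One term of the periodization is the integrand of~\eqref{eq:Q}. The others have displacement at least $1/2$, so their sum is at most $C\kappa^{-d/2}e^{-c/(\kappa W)}\leq\kappa$. Integrating in $x$ gives $|\Theta_\kappa(t)-Q_\kappa(t)|\leq2\kappa^{2/5}Q_\kappa(t)+4\kappa$, which proves the proposition. \qed

\section{Small-ball estimate}\label{app:small}

We prove Proposition~\ref{prop:small}. The idea is to find $p$ of the coordinates $\xi_j$ in which $F$ is quantitatively invertible. Here $b$ depends only on $d,r,p$.

\emph{Step 1: Short pulses.} Fix $u\in\mathcal B$. Let $\beta\geq0$ be smooth, supported in $(0,1)$, with integral one. For $\tau\in(0,1)$, set $h_i(t,x)=\tau^{-1}\beta(t/\tau)V_i(x)$ on $0\leq t<1$, and extend periodically. For $t\in[0,1]$, the time derivative of $(D\varphi_t)^{-1}V_i\circ\varphi_t$ is bounded in $C^1$ by $C\norm{V_i}_{C^2}$. Hence $\norm{\widetilde h_i-V_i}_{C^1}\leq C\tau R$. Taking $\tau$ to be a sufficiently high power of $R^{-1}$, we obtain from (i) and (ii) that
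\[
 |\det(DF(u)h_i)_{i\leq p}|\geq1/(2R),\qquad\norm{h_i}_{C^{d+6}}\leq R^b .
\]

\emph{Step 2: Selection of coordinates.} Expand $h_i=\sum_jc_{ij}e_j$. Let $\nu_j$ be one plus the frequency of $e_j$, so that $\nu_j\approx j^{1/(d+1)}$. Then $|c_{ij}|\leq R^b\nu_j^{-d-6}$ and $\norm{e_j}_{C^3}\leq C\nu_j^3$. The part of the series with $j>J$ therefore has $C^3$ norm at most $R^bJ^{-2/(d+1)}$.

We take $J$ to be a sufficiently high power of $R$, so that the determinant is still at least $1/(4R)$ after truncation. By multilinearity, there are indices $j_1<\dots<j_p\leq J$, depending on $u$, such that
\begin{equation}\label{eq:indices}
 |\det(DF(u)e_{j_1},\dots,DF(u)e_{j_p})|\geq R^{-b}.
\end{equation}

\emph{Step 3: Volume bound.} Fix one of the at most $J^p$ choices of indices, and condition on all the other $\xi_j$. Then $u$ is an affine function of $\xi=(\xi_{j_1},\dots,\xi_{j_p})\in[-1,1]^p$, with $\p u/\p\xi_j=\varepsilon j^{-r-2}e_j$. Where $F$ is defined, its first and second derivatives in $\xi$ are at most $CR$.

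Call $\xi$ \emph{marked} if $u\in\mathcal B$ and~\eqref{eq:indices} holds. At a marked point, the smallest singular value of $\p_\xi F$ is at least $R^{-b}$. Divide $[-1,1]^p$ into cubes whose side is a sufficiently high power of $R^{-1}$. On any cube containing a marked point, $F$ is then defined and satisfies $|F(\xi)-F(\xi')|\geq R^{-b}|\xi-\xi'|$. The part of such a cube on which $|F-y|\leq\delta$ has volume at most $R^b\delta^p$.

There are at most $R^b$ cubes. We sum over them, integrate in the remaining coordinates, and sum over the choices of indices. By Step 2, every $u\in\mathcal B$ is marked for some choice, so the proposition follows. \qed

\begin{thebibliography}{99}

\bibitem{Adam} A.~Adam, \emph{Generic non-trivial resonances for Anosov diffeomorphisms}, Nonlinearity 30 (2017), 1146--1164.

\bibitem{AB} D.~Albritton and R.~Beekie, \emph{Sharp uniform-in-diffusivity mixing rates for passive scalars in parallel shear flows}, arXiv:2511.18536.

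\bibitem{AX} C.~An and X.~Xu, \emph{Lower bounds for advection-diffusion equations: an exploration with AI-generated proofs}, arXiv:2605.20623.

\bibitem{Batchelor} G.~K. Batchelor, \emph{Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1}, J. Fluid Mech. 5 (1959), 113--133.

\bibitem{BBP} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith, \emph{Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes}, Probab. Theory Related Fields 179 (2021).

\bibitem{CC} R.~Chemnitz and D.~Chemnitz, \emph{Mixing at the Batchelor scale for white-in-time flows}, preprint.

\bibitem{CDMV} P.~Cvitanovi\'c, C.~P. Dettmann, R.~Mainieri, and G.~Vattay, \emph{Trace formulas for stochastic evolution operators: weak noise perturbation theory}, J. Stat. Phys. 93 (1998).

\bibitem{DZ} S.~Dyatlov and M.~Zworski, \emph{Stochastic stability of Pollicott--Ruelle resonances}, Nonlinearity 28 (2015).

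\bibitem{FI} Y.~Feng and G.~Iyer, \emph{Dissipation enhancement by mixing}, Nonlinearity 32 (2019).

\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati, and J.~Yoo, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv:2411.10419.

\bibitem{HSY} B.~R. Hunt, T.~Sauer, and J.~A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

\bibitem{Jezequel} M.~J\'ez\'equel, \emph{Distribution of Ruelle resonances for real-analytic Anosov diffeomorphisms}, arXiv:2212.09881.

\bibitem{JZ} L.~Jin and M.~Zworski, \emph{A local trace formula for Anosov flows}, with appendices by F.~Naud, Ann. Henri Poincar\'e 18 (2017).

\bibitem{KH} V.~Yu. Kaloshin and B.~R. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007), 89--170.

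\bibitem{LM} K.~L. Liss and J.~C. Mattingly, \emph{The Batchelor spectrum for a deterministically driven passive scalar}, arXiv:2603.08904.

\bibitem{LH} W.~Liu and G.~Haller, \emph{Strange eigenmodes and decay of variance in the mixing of diffusive tracers}, Phys. D 188 (2004), 1--39.

\bibitem{MD} C.~J. Miles and C.~R. Doering, \emph{Diffusion-limited mixing by incompressible flows}, Nonlinearity 31 (2018).

\bibitem{Nash} J.~Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958), 931--954.

\bibitem{Pierrehumbert} R.~T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals 4 (1994).

\bibitem{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).

\bibitem{RHG} D.~Rothstein, E.~Henry, and J.~P. Gollub, \emph{Persistent patterns in transient chaotic fluid mixing}, Nature 401 (1999), 770--772.

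\bibitem{Rowan} K.~Rowan, \emph{Superexponential dissipation enhancement on $\T^d$}, arXiv:2509.02081.

\bibitem{Seis} C.~Seis, \emph{Bounds on the rate of enhanced dissipation}, Comm. Math. Phys. 399 (2023).

\bibitem{Simon} B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\bibitem{Stacy} D.~Stacy, \emph{Lyapunov exponents for passive scalars in white-in-time flows}, arXiv:2609.26588.

\bibitem{TZ} Z.~Tao and M.~Zworski, \emph{Optimal enhanced dissipation for contact Anosov flows}, arXiv:2311.01000.

\end{thebibliography}

\end{document}
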